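\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\title{Tensor Renormalization Group for Quantum Lattice Systems:\\ Optimal Bond Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how large the bond dimension $D$ of a tensor network must be to approximate, with global error $\eps$, a thermal state of $N$ quantum spins with local interactions on the $d$-dimensional lattice. At any fixed temperature, the worst-case answer is $\log D=(\log (N/\eps))^{1/(d+1)}$, up to powers of $\log\log(N/\eps)$. The same law holds for ground states of weakly coupled spins, and the upper bound also holds for time evolution. In particular $D=N^{o(1)}$ suffices for inverse polynomial error in every dimension. This answers a question of Kuwahara, Alhambra and Anshu. The earlier bounds for $d\ge2$ were polynomial in $N$. The proof rests on an exact renormalization group (RG) transformation in the spirit of Kennedy and Rychkov. A block tensor is expanded in diagrams, each diagram is cut in its own way, and the pieces are reconnected in a new arrangement. As a by-product, every polynomial of degree $m\le N$ in a local Hamiltonian is exactly a tensor network with $\log D\le m^{1/(d+1)+o(1)}$.
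\end{abstract}

\tableofcontents

\section{Introduction}

Tensor networks describe a state of $N$ quantum spins by one small tensor per site. On the $d$-dimensional lattice these descriptions are called projected entangled pair states and operators (PEPS and PEPO); see \cite{RMP} for a review. Their quality is governed by one parameter, the bond dimension $D$. A basic question about the method is how $D$ has to grow with $N$ and with the required accuracy $\eps$.

In one dimension there is a well-established expectation. Corner transfer matrix spectra of solvable models suggest that away from criticality the truncation error behaves as $\exp(-c\log^2D)$ \cite{OHA}, which means $\log D\sim\log^{1/2}(N/\eps)$. For gapped ground states, Arad, Kitaev, Landau and Vazirani \cite{AKLV} proved such a bound with exponent $3/4$. For thermal states, Kuwahara, Alhambra and Anshu \cite{KAA} reached the exponent $1/2$. In both cases $D$ grows more slowly than any power of $N$.

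Less is known for $d\ge2$. Hastings \cite{Hastings} approximated thermal states by PEPOs using a cluster expansion; see also \cite{Kliesch}. Molnar, Schuch, Verstraete and Cirac \cite{MSVC} brought the bond dimension down to $(N/\eps)^{O(\beta)}$. To our knowledge this has remained the best general bound on the global approximation problem at fixed $\beta$.\footnote{If only local observables are to be reproduced, $D$ can be taken independent of $N$ \cite{AC}. We consider global approximation throughout.} Ref.~\cite{KAA} asked whether a sublinear bond dimension is possible for $d\ge2$. It identified the obstacle as the lack of an economical PEPO for polynomials in the Hamiltonian.

In this paper we answer that question and find the optimal exponent. We will show that, up to powers of $\log\log(N/\eps)$,
\begin{equation}\label{law}
\log D=\bigl(\log (N/\eps)\bigr)^{1/(d+1)}
\end{equation}
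is sufficient, and in general necessary, for thermal states at any fixed temperature. We will prove the same for ground states of weakly coupled spins. Thus the counterpart of $\exp(-c\log^2D)$ in dimension $d$ is $\exp(-(\log D)^{d+1+o(1)})$. The exponent in \eqref{law} improves as $d$ grows.

Our construction is in the spirit of the rigorous tensor RG of Kennedy and Rychkov \cite{KR1,KR2}, developed for the phase diagram of classical 2D models. They transform the network exactly, with no limit on its bond dimension, and extract estimates from analyticity. In the central step \cite[Sec.~6.3]{KR2}, after inserting disentanglers, they expand a block tensor in diagrams and cut each diagram separately. Different diagrams receive disjoint index sets on the new bond, so no cross terms arise, and the halves are then reconnected in a different grouping.

Our step differs from this operation in two ways. The \emph{position} of the cut will depend on the diagram, and the pieces will be \emph{moved} to wherever the lattice has room for them. This spreads the rare, highly entangled parts of a state over many bonds. As in \cite{KR2} the RG step is exact. We truncate only once, and control that truncation by Cauchy estimates.

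Several ingredients are borrowed. Averaging over the position of a cut is the key to \cite{AKLV}, and was used for the enumeration of lattice walks in \cite{Zbarsky}. Laying out a graph by recursive separation is classical in circuit design \cite{BL}. Our disentanglers are the block decomposition of Haah, Hastings, Kothari and Low \cite{HHKL}. For ground states we use the Kirkwood--Thomas method \cite{KT,DK,Yarotsky,BDL}.

Here is the plan. Sec.~\ref{tensors} fixes notation and lists elementary operations on tensor networks. In Sec.~\ref{models} we express exponentials and ground states through networks in $d+1$ dimensions. Sec.~\ref{strategy} states the main theorems and explains where the exponent comes from. The RG map is built in Sec.~\ref{RG}. In Sec.~\ref{bounds} we use it to prove the upper bounds, and we prove the lower bound. Sec.~\ref{final} lists open problems.

\section{Tensors}\label{tensors}

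Let $\Lambda=\{1,\dots,L\}^d$, $d\ge1$, and $N=L^d$. Each site carries the space $\mathbb C^q$, and $\cE$ is the set of nearest-neighbor edges. A box is a product of intervals, and distances are measured in the sup norm. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_p$ for Schatten norms. Unless stated otherwise, positive constants $C,c$ and those in $O(\cdot)$ depend only on $d$, $q$ and the parameter $J$ of Sec.~\ref{GS}. They may change from line to line.

\subsection{PEPOs. Products, sums and wiring}

A PEPO has one tensor at each site of $\Lambda$, with two physical legs and one leg for each incident edge. Contracting along the edges gives an operator on $(\mathbb C^q)^{\otimes\Lambda}$. The bond dimension $D$ is the largest dimension of a contracted leg. A PEPS has one physical leg per site and gives a vector. A PEPO \emph{lives on} a box if all tensors outside the box are identity operators with legs of dimension one.

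We will use three operations.
\begin{itemize}
\item \emph{Product.} When PEPOs are multiplied, the dimensions multiply edge by edge.
\item \emph{Direct sum.} A linear combination of $M$ PEPOs of bond dimension $D$ living on a box is a PEPO of bond dimension $MD$ living on that box. Indeed, give the summands disjoint index sets. Since the box is connected, cross terms vanish.
\item \emph{Wiring.} Take any finite tensor network. Assign each tensor to a site and each contracted leg to a lattice path between the appropriate sites. Contracting everything that sits at one site, we obtain a network on the lattice. The dimension of an edge is the product of the dimensions of the legs routed through it.
\end{itemize}
For wiring we need a standard routing bound; see e.g.~\cite{AB}.

\begin{lemma}\label{routing}
Consider a list of (source, target) pairs in a cube of side $S$. Suppose each site occurs at most $\Delta$ times as a source and at most $\Delta$ times as a target. Then the pairs can be joined inside the cube by paths which use each edge at most $2\Delta S$ times.
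\end{lemma}

\begin{proof}
For $d=1$ there are at most $\Delta S$ pairs. For $d>1$, view each pair as joining the line in direction $d$ through its source to the line through its target. This is a bipartite multigraph of degree at most $\Delta S$. By K\"onig's theorem it is a union of $\Delta S$ matchings. Assign $\Delta$ matchings to each of the $S$ layers $x_d=\mathrm{const}$. Route each pair along its source line to its layer, then within the layer, then along its target line. Each line is used at most $2\Delta S$ times, and the induction hypothesis applies within each layer.
\end{proof}

\subsection{Circuits}\label{circuits}

Given a size parameter $P\ge2$, a \emph{word} is a leg of dimension at most $P^C$. One of its values is called blank. A \emph{gate} is a function from $O(1)$ words to $O(1)$ words, and a \emph{circuit} is an acyclic composition of gates. Copying a word counts as a gate. Replace each gate by the $0/1$ tensor of its graph. Then a circuit which tests a condition, with its output fixed to ``true'', becomes a tensor network whose value is exactly the indicator of that condition.

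The \emph{pairing test} asks whether every non-blank value among $n$ given words occurs exactly twice. It needs $O(n\log^2n)$ gates: sort the words by Batcher's network \cite{Batcher} and compare neighbors.

\section{From lattice models to tensor networks}\label{models}

\begin{definition}
A \emph{space-time network} $\cN$ on a box $b\subset\Lambda$ has a tensor at each point $(v,t)$, where $v\in b$ and $t\in\{1,\dots,T\}$ is a time slot. Vertical legs join $(v,t)$ to $(v,t+1)$, and the lowest and highest vertical legs are physical. For each slot and each edge of $b$ there is a horizontal leg, whose index set contains a distinguished element $0$. The network has \emph{size} at most $P$ if $T$ and all leg dimensions are at most $P$.
\end{definition}

A \emph{diagram} is an assignment of indices to legs, and its weight is the product of the corresponding tensor elements. A horizontal leg is \emph{occupied} if its index is not $0$. Let $n_e$ be the number of occupied legs above the edge $e$. We write $n=(n_e)$ and $|n|=\sum_en_e$. The operator obtained by summing only over the diagrams with given $n$ is denoted by $\cN_n$.

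Below we attach a complex coupling $z_e$ to each edge. For a function $G(z)$ analytic near $0$, we denote by $G_n$ the coefficient of $\prod_ez_e^{n_e}$. The aim of this section is to write $G_n$ in terms of a few networks, with coefficients which do not depend on $n$.

\subsection{Exponentials}

Consider a nearest-neighbor Hamiltonian\footnote{Finite-range interactions reduce to this case by grouping sites.}
\begin{equation}\label{H}
H=\sum_{e\in\cE}h_e,\qquad h_e=h_e^\dagger,\quad\|h_e\|\le1 .
\end{equation}
The next lemma is Richardson extrapolation of the Trotter formula, as in multi-product formulas \cite{CW}.

\begin{lemma}\label{trotter}
Let $\zeta\in\mathbb C$, $m\ge1$ and $G(z)=\exp(-\zeta\sum_{e\subset b}z_eh_e)$. There are networks $\cN^1,\dots,\cN^{m+1}$ on $b$ of size at most $Cm$, and numbers $\alpha_M$, such that $G_n=\sum_M\alpha_M\cN^M_n$ whenever $|n|\le m$.
\end{lemma}

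\begin{proof}
Split the edges into $2d$ matchings, order them accordingly, and put
\[
1+Y=\prod_{e\subset b}(1-\zeta z_eh_e/M).
\]
Each $h_e$ is a sum of $q^2$ tensor products. Give these the indices $1,\dots,q^2$, and give the identity the index $0$. We obtain a network $\cN^M$ with $2dM$ slots such that
\[
\cN^M_n=\bigl((1+Y)^M\bigr)_n=\sum_{j\le|n|}\binom Mj(Y^j)_n .
\]
Here $(Y^j)_n$ is $M^{-|n|}$ times an operator independent of $M$. So $\cN^M_n$ is a polynomial in $1/M$ of degree at most $|n|$. Its constant term comes from $j=|n|$ and equals $G_n$. Take for $\alpha_M$ the Lagrange coefficients which recover the value at $0$ from the nodes $1/M$.
\end{proof}

\subsection{Ground states}\label{GS}

By a \emph{weakly coupled system} we mean
\begin{equation}\label{weak}
H_0+\lambda H,\qquad H_0=\sum_vh_v,\qquad\lambda\in[-\lambda_0,\lambda_0],
\end{equation}
with $H$ as in \eqref{H}. Each $h_v$ is diagonal in an orthonormal basis $\ket0,\dots,\ket{q-1}$, annihilates $\ket0$, and has its other eigenvalues in $[1,J]$. The constant $\lambda_0\in(0,1]$ is small and independent of $L$. For such $\lambda$ the ground state is known to be nondegenerate, with a uniform gap \cite{Yarotsky}.

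We also write $\ket0$ for the product vector. For a set of sites $X$ with labels $i_v\ne0$, put $\sigma_X=\prod_{v\in X}\ket{i_v}\bra0_v$. These operators, with $\sigma_\emptyset=1$, span a commutative algebra $\cA$. Every vector $\phi$ equals $[\phi]\ket0$ for a unique $[\phi]\in\cA$. For $\Theta=\sum_{X\ne\emptyset}\theta_X\sigma_X$ let $|\Theta|=\max_v\sum_{X\ni v}|\theta_X|$. The following lemma is the Kirkwood--Thomas expansion. Since we need complex couplings, we prove it in Appendix \ref{appKT}.

\begin{lemma}\label{KT}
If $\lambda_0$ is small, there is $\Theta(z)$, analytic for $|z_e|<16$ and with $|\Theta(z)|\le1$, such that $e^{\Theta(z)}\ket0$ is an eigenvector of $H_0+\lambda\sum_ez_eh_e$. At $z\equiv1$ it is the ground state, and $\Theta(0)=0$. The coefficient $\Theta_n$ vanishes unless the edges with $n_e>0$ form a connected set, and it acts only on the endpoints of these edges.
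\end{lemma}

Let $\Theta_b(z)$ be $\Theta(z)$ with the couplings not contained in the box $b$ set to zero.

\begin{lemma}\label{replica}
Let $G(z)=e^{\pm\Theta_b(z)}$ and $m\ge\max(|b|,2)$. There are at most $m^C$ networks $\cN^i$ on $b$, of size at most $m^C$, and numbers $\alpha_i$, such that the operators $G'_n=\sum_i\alpha_i\cN^i_n$ lie in $\cA$ and
\[
\sum_{|n|\le m}\|G_n-G'_n\|\le e^{-m^2}.
\]
\end{lemma}

\begin{proof}
We work on the sites of $b$. Put $\varrho=(10(J+d)m)^{-2}$. For complex $|\eta|\le\varrho$ and $|z_e|\le\varrho$, define the transfer operator
\[
\mathcal T=\prod_v(1-\eta h_v)\prod_e(1-\eta\lambda z_eh_e)=1-\eta(H_0+R).
\]
Then $R$ is a polynomial in $(\eta,z)$, $\|R\|\le1/10$, and $R=\lambda\sum z_eh_e$ at $\eta=0$.

Integrate the resolvent of $H_0+R$ over the circle of radius $1/2$. We find a simple eigenvalue $\mu$ with $|\mu|\le1/10$, whose spectral projector is within $1/4$ of $\ket0\bra0$. So the eigenvector $\phi(\eta,z)$ normalized by $\langle0|\phi\rangle=1$ is analytic, has norm at most $2$, and satisfies $[\phi(0,z)]=e^{\Theta_b(z)}$. The remaining spectrum is enclosed by the contour at distance $1/5$ from $[1,Jm]$. On this contour the resolvent is bounded by $10$, and $|1-\eta\xi|\le1-4\eta/5$ for its points $\xi$ and real $\eta\in(0,\varrho]$. For such $\eta$, put $u=\mathcal T^T\ket0$ and $u_0=\langle0|u\rangle$. We get
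\begin{equation}\label{power}
\|u/u_0-\phi(\eta,z)\|\le Cm\,e^{-\eta T/2}
\end{equation}
as soon as the right side is small. In particular $u_0\ne0$.

Since $[\phi]-1$ is nilpotent, $[\phi]^{-1}=\sum_{j\le m}(1-[\phi])^j$. Thus the maps $\phi\mapsto[\phi]^{\pm1}$ are bounded and Lipschitz, with constant $e^{Cm^2}$, on the vectors with $\langle0|\phi\rangle=1$ and $\|\phi\|\le3$.

Next we extrapolate to $\eta=0$. Take an integer $Q\ge m^2$, the nodes $\eta_i=i\varrho/(10Q)$, $1\le i\le Q$, and $T=\lceil4Q/\eta_1\rceil$. The weights $w_i=(-1)^{i-1}\binom Qi$ reproduce the value at $0$ of any polynomial of degree less than $Q$, and $\sum|w_i|\le2^Q$. The Taylor remainder of order $Q$ of $[\phi]^{\pm1}$ at the nodes is at most $e^{Cm^2}10^{-Q}$. Together with \eqref{power} this gives, for large $Q$,
\[
\Bigl\|G(z)-\sum_iw_i\,[u/u_0]^{\pm1}\big|_{\eta=\eta_i}\Bigr\|\le e^{Cm^2-Q}\qquad(|z_e|\le\varrho).
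\]
Let $G'_n$ be the Taylor coefficients of the sum. There are at most $(dm+1)^m$ indices with $|n|\le m$, and Cauchy's estimate costs a factor $\varrho^{-m}$. So the claimed bound holds if $Q$ is a large constant times $m^2$.

It remains to produce the networks. At $z=0$ we have $[u]=1$ and $u_0=1$. By the binomial series, $([u]^pu_0^{p'})_n$ is a polynomial of degree at most $|n|$ in the integers $p,p'$. For $|n|\le m$, its value at $(\pm1,\mp1)$ is therefore a fixed linear combination of its values at $p,p'\in\{0,\dots,m\}$.

For these $p,p'$, add an auxiliary spin at each site. To apply $[u]$, prepare the auxiliary spins in $\ket0$ and act on them with $\mathcal T^T$. Then read off the auxiliary index $i$ at each site, and apply $\ket i\bra0$ to the physical spin if $i\ne0$. To multiply by $u_0$, project the auxiliary spins on $\bra0$ instead. Stack $p+p'$ such stages and index the horizontal legs as in Lemma \ref{trotter}. Occupied legs correspond to factors of $z_e$, and the size is at most $m^C$.
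\end{proof}

\section{Bond dimension: results and general strategy}\label{strategy}

We can now state the results.

\begin{theorem}\label{thmexp}
Let $H$ be as in \eqref{H}, $\tau\in\mathbb C$ and $0<\eps\le1/2$. Suppose $k=\log((1+|\tau|)N/\eps)$ satisfies $3\le k\le N$. There is a PEPO $X$ such that
\begin{equation}\label{approx}
\|X-e^{-\tau H}\|_p\le\eps\,\|e^{-\tau H}\|_p
\end{equation}
for all $p\in[1,\infty]$, and
\[
\log D\le C(1+|\tau|)\,k^{1/(d+1)}(\log k)^C .
\]
\end{theorem}

The case $\tau=\beta$, $p=1$ is the thermal state in trace norm. The case $\tau=\beta/2$, $p=2$ is its purification, and imaginary $\tau$ with $p=\infty$ is time evolution.

\begin{theorem}\label{thmgs}
Let $0<\eps\le1/2$ and suppose $k=\log(N/\eps)$ satisfies $3\le k\le N$. The normalized ground state of a weakly coupled system is within norm distance $\eps$ of a PEPS with $\log D\le Ck^{1/(d+1)}(\log k)^C$.
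\end{theorem}

\begin{theorem}\label{thmpoly}
Let $H$ be as in \eqref{H} and $3\le m\le N$. Every polynomial in $H$ of degree at most $m$ equals a PEPO with $\log D\le Cm^{1/(d+1)}(\log m)^C$.
\end{theorem}

\begin{theorem}\label{thmlower}
Let $q=2$, and fix $\beta>0$ and $\lambda\in(0,\lambda_0]$. There are $c,k_0>0$, depending on $d,\beta,\lambda$, with the following property. Let $0<\eps\le1/2$ and $k=\log(N/\eps)\in[k_0,N]$.

(a) For some Hamiltonian \eqref{H}, every PEPO satisfying \eqref{approx} with $\tau=\beta$ and $p=2$ has
\begin{equation}\label{lower}
\log D\ge c\,(k/\log k)^{1/(d+1)} .
\end{equation}
The same holds for $p=1$ if $\eps\le1/N$.

(b) For some system \eqref{weak}, every PEPS within distance $\eps$ of the normalized ground state satisfies \eqref{lower}.
\end{theorem}

Let us explain informally where the exponent comes from. To reach accuracy $e^{-k}$ we must keep diagrams with about $k$ occupied legs in one small region. These may all lie above one edge, and storing them there costs $\log D\sim k$. This is the polynomial bound.

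Instead, cut the lattice into cubes of side $r$, choosing the offset of the grid to suit the diagram. For some offset only $k/r$ occupied legs cross the grid. A face of a cube has $r^{d-1}$ edges, so if we can spread the information evenly we pay $k/r^d$ per edge. Moving the $r^d$ physical indices around inside a cube costs $r$ per edge. The two costs balance at $r=k^{1/(d+1)}$.

The difficulty is the inside of a cube. Its contraction is a tensor with about $e^{r^d}$ components, while a network with $\log D\sim r$ has only $e^{O(r)}$ parameters. For $d\ge2$ we must therefore use the structure of this tensor. We will show that the block tensor at scale $Ks$ is an exact contraction of about $K^{d+1}$ block tensors at scale $s$. There are $K^d$ subcubes, so each has to host about $K$ of them. Thus one RG step multiplies both the side of the cube and $\log D$ by about $K$, which is what we need.

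\section{RG map construction}\label{RG}

Fix an even integer $K\ge3d$, and let $r=K^j$ with $1\le j\le K$. For an \emph{offset} $a\in\{0,\dots,r-1\}$, the planes $x_i\in a+\frac12+r\mathbb Z$, $1\le i\le d$, cut a box $b$ into \emph{$a$-cells}. For a cell $B$, let $\partial B$ be the set of edges of $b$ with exactly one endpoint in $B$. Let $\cE(B)$ be the set of edges of $b$ whose lower endpoint is in $B$. For a set of edges $F$ write $n(F)=\sum_{e\in F}n_e$.

\begin{definition}\label{adm}
The offset $a$ is \emph{good} for $n$ if $n(\partial B)<r^d$ for all $a$-cells $B$. We call $n$ \emph{admissible} if some offset is good and $n(\cE(B))<2^{-d}r^{d+1}$ for all $0$-cells $B$.
\end{definition}

\begin{theorem}\label{thmRG}
Let $2r\le L$ and $P\ge r$. Let $\cN$ be a space-time network of size at most $P$ on a box $b$, and let $f:\mathbb Z_{\ge0}\to\mathbb C$ vanish above $P$. Then
\[
\sum_{n\ \mathrm{admissible}}f(|n|)\,\cN_n
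\]
equals a PEPO with $\log D\le CK^{d+7}\,r\log P$. This PEPO lives on the box of sites within distance $2r$ of $b$.
\end{theorem}

No smallness is assumed here, and nothing is approximated. The proof takes four steps and occupies the rest of this section.

As a preparation, add to the vertical index at each site $2d$ counters. They start at zero and count the occupied legs above the incident edges. Then $n$ can be read off from the top legs, and the vertical dimension is still at most $P^C$.

In Steps 1--3 we fix a cell $B_0$ and consider only the tensors above it. Coordinates are stored modulo $4r$. One word then suffices for the name of a leg together with its index, or for any count of legs above $B_0$.

\subsection{Step 1 - block tensors}

A \emph{region} is a set $R=B\times I$, where $B\subset B_0$ is a box and $I$ is an interval of slots. A diagram on $R$ assigns indices to all legs touching $R$. Its weight is the product of the tensor elements in $R$. Let $n_{\rm in}$ be the number of occupied legs with both ends in $R$, and $n_{\rm side}$ the number with exactly one end in $R$.

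Let $s\in\{K,K^2,\dots,r\}$. The \emph{$s$-load} of the diagram is $n_{\rm in}+(s/K)n_{\rm side}$. We call the diagram \emph{$s$-light} if the sides of $B$ are at most $s$ and
\begin{equation}\label{light}
n_{\rm in}+\frac sK\,n_{\rm side}\le\Bigl(1+\frac{3d}K\Bigr)s^{d+1}.
\end{equation}

The \emph{record} of a diagram has two parts.
\begin{itemize}
\item The \emph{header} contains $R$ and two \emph{profiles}. The first gives, for each plane $x_i\in\frac12+\mathbb Z$ which cuts or bounds $B$, the number of occupied legs of the diagram crossing it. The second gives the same numbers for the last slot of $I$ alone.
\item The \emph{list} contains the pair (leg, index) for every vertical leg leaving $R$ and every occupied leg leaving $R$. It is written in increasing order.
\end{itemize}
The header determines the load, with and without the last slot. For an $s$-light diagram the header takes $O(s)$ words. By \eqref{light} the list takes at most $2s^d+(K+3d)s^d\le3Ks^d$ words. We pad both parts with blanks to a fixed length.

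The \emph{block tensor} $A_s$ has one leg for each of these words. We define $A_s(\rho)$ as the total weight of the $s$-light diagrams with record $\rho$. This is zero if there is no such diagram, with one exception: the entirely blank record has $A_s=1$. Note that the region is one of the indices. So a copy of $A_s$ can stand for any region, wherever that copy is placed on the lattice.

\subsection{Step 2 - cutting a diagram}

Let $S=Ks\le r$, and take an $S$-light diagram on $R=B\times I$. We cut it by the following two rules.

\emph{Space.} Each leg counted by $n_{\rm in}$ crosses the planes $x_i\in a+\frac12+s\mathbb Z$ for exactly one $a\in\{0,\dots,s-1\}$. Choose the least $a$ for which at most $n_{\rm in}/s$ of these legs cross. Those of the chosen planes which cut $B$ divide $R$ into at most $(K+1)^d$ columns.

\emph{Time.} Go up each column separately. End the current piece after the first slot at which its $s$-load reaches $s^{d+1}$, or at the top of the column. Equivalently, every piece has $s$-load less than $s^{d+1}$ without its last slot, and every piece except the topmost has $s$-load at least $s^{d+1}$.

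\begin{lemma}\label{pieces}
All pieces are $s$-light. Their number is at most $M:=(K+\kappa)K^d$, where $\kappa=3d+4+2^d$.
\end{lemma}

\begin{proof}
One slot of a column has $s$-load at most $ds^d+(s/K)2ds^{d-1}\le3ds^d\le(3d/K)s^{d+1}$. This proves the first claim.

Each occupied leg on a cutting plane becomes a side leg of two columns. So the total $s$-load of the columns is at most
\[
n_{\rm in}+\frac sK\Bigl(\frac{2n_{\rm in}}s+n_{\rm side}\Bigr)
\le\Bigl(1+\frac2K\Bigr)\Bigl(1+\frac{3d}K\Bigr)S^{d+1}\le(K+3d+4)K^d\,s^{d+1}.
\]
The load is additive over slots. Hence at most $(K+3d+4)K^d$ pieces are not topmost. At most $(K+1)^d\le2^dK^d$ are topmost.
\end{proof}

The profiles of the diagram can be computed from the headers of its pieces. For the first profile, add the first profiles of all pieces and divide by two on the cutting planes. For the second, do the same with the second profiles of the topmost pieces.

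\subsection{Step 3 - main RG step}

Let $\rho$ be a string of words in the format of scale $S$, and $\rho_1,\dots,\rho_M$ strings in the format of scale $s$. Let $\chi(\rho;\rho_1,\dots,\rho_M)$ be the indicator that conditions (H) and (L) both hold.
\begin{itemize}
\item[(H)] Either all headers are blank, or all of the following are true.
\begin{itemize}
\item The header of $\rho$ names a region $R$ with sides at most $S$, and satisfies \eqref{light} at scale $S$.
\item The non-blank headers among the $\rho_i$ come first. Their regions, in lexicographic order, partition into time intervals the columns which the space rule prescribes for the header of $\rho$.
\item Their loads obey the time rule.
\item The profiles of $\rho$ equal those computed from the $\rho_i$.
\end{itemize}
\item[(L)] The list of $\rho$ is strictly increasing and then padded with blanks, and each of its entries names a leg leaving $R$. The $M+1$ lists together pass the pairing test.
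\end{itemize}

\begin{lemma}[RG equation]\label{RGeq}
We have
\begin{equation}\label{RGmap}
A_{S}(\rho)=\sum_{\rho_1,\dots,\rho_M}\chi(\rho;\rho_1,\dots,\rho_M)\prod_{i=1}^MA_s(\rho_i).
\end{equation}
\end{lemma}

\begin{proof}
If the header of $\rho$ is blank, both sides are $1$ for a blank list and $0$ otherwise. So assume it is not blank, and expand each $A_s(\rho_i)$ in diagrams. By Lemma \ref{pieces}, cutting an $S$-light diagram with record $\rho$ gives a term on the right, with the same weight. Different diagrams give different terms.

Conversely, take a term on the right. By (H) its regions partition $R$. A leg joining two of these regions cannot be named in the list of $\rho$. By the pairing test, it occurs in the lists of both regions with the same index, or in neither list. In the second case it is horizontal and has index $0$ on both sides. So the diagrams glue to a diagram on $R$.

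A leg leaving $R$ touches only one of the regions. So the pairing test also forces the list of $\rho$ to be the list of the glued diagram. By (H), the header of $\rho$ is its header, the glued diagram is $S$-light, and the two rules cut it into exactly the given pieces. Thus cutting is a bijection which preserves weights.
\end{proof}

We now lay out \eqref{RGmap} on the lattice.

\begin{lemma}\label{layout}
For $s\in\{K,\dots,r\}$, the tensor $A_s$ is the contraction of a network on a cube of side $s$, with at most $CK$ open words at each site and at most $CK^{d+7}s$ words on each edge.
\end{lemma}

\begin{proof}
At each scale we spread the $O(Ks^d)$ open words evenly over the cube. Let $w(s)$ be the number of words per edge that our construction uses. For $s=K$ we put the whole tensor at one site, so $w(K)\le CK^{d+1}$.

Divide the cube of side $S=Ks$ into $K^d$ subcubes, and superpose $K+\kappa$ copies of the network for $A_s$ on each. This gives the $M$ factors in \eqref{RGmap}. It uses $(K+\kappa)w(s)$ words per edge and leaves $O(K^2)$ words per site to be attached to $\chi$.

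Condition (H) involves only $O(Ms+S)=O(K^dS)$ words. We implement it by a single tensor, and route these words to it along arbitrary paths.

Condition (L) involves $O(K^2S^d)$ words. Apart from the pairing test it needs $O(1)$ gates per word, which pass the name of $R$ along the list of $\rho$ and compare successive entries. Since $S\le K^K$, we have $\log(K^2S^d)\le CK^2$. So (L) is tested by $O(K^6S^d)$ gates. We spread them evenly and apply Lemma \ref{routing} with $\Delta=O(K^6)$.

Altogether,
\[
\frac{w(Ks)}{Ks}\le\Bigl(1+\frac\kappa K\Bigr)\frac{w(s)}s+CK^{d+6}.
\]
There are at most $K$ scales, and $(1+\kappa/K)^K\le e^\kappa$. The lemma follows.
\end{proof}

\begin{remark}
It matters that the prefactor in this recursion is $1+O(1/K)$ and not a larger constant. This is why side legs enter the load with weight $s/K$ rather than $s$.
\end{remark}

\subsection{Step 4 - reconnecting the cells}

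Fix an offset $a$. We first construct the sum over those admissible $n$ whose least good offset is $a$. An $a$-cell $B$ meets at most $2^d$ of the $0$-cells. So for such $n$ the diagram on $B\times\{1,\dots,T\}$ has $n_{\rm in}\le r^{d+1}$ and $n_{\rm side}\le r^d$. In particular it is $r$-light.

For each $a$-cell $B$, lay out its tensor $A_r$ on a cube of side $r$ in $\Lambda$ containing $B$. Fix the region in its header to be $B\times\{1,\dots,T\}$, and sum over the profiles. For each face between two cells, introduce a shared list of $3Kr^d$ words. We require it to be strictly increasing, padded with blanks, and to name only horizontal legs through that face. At each site of $B$, form two more words from the names and indices of its bottom and top legs.

Now apply the pairing test to the list of $A_r$, the lists of the faces of $B$, and these $2|B|$ words. As in Lemma \ref{RGeq}, the result is the sum over all diagrams of $\cN$ which are $r$-light above each $a$-cell, each counted once. The bottom and top indices are available at their own sites.

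Each cell needs $O(K^5r^d)$ gates, which we spread over its cube. The cubes of two adjacent cells fit in a cube of side $2r$ in $\Lambda$, and there we use Lemma \ref{routing}. Every edge lies in $O(1)$ of the cubes used. So far, then, we have $O(K^{d+7}r)$ words per edge.

The counters make $n_e$ available at the endpoints of $e$. To decide whether an offset $a'$ is good, add up $n(\partial B)$ along a spanning tree of each $a'$-cell, and collect the answers along a spanning tree of $b$. This takes $O(1)$ words per edge for each $a'$, hence $O(r)$ in total. In the same way we test the bounds on $n(\cE(B))$ and compute $\min(|n|,P+1)$. A final tensor gives the factor $f(|n|)$ if $n$ is admissible with least good offset $a$, and zero otherwise.

The direct sum over the $r$ values of $a$ is the required PEPO. This completes the proof of Theorem \ref{thmRG}. \qed

\section{Bond dimension of thermal states and ground states}\label{bounds}

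Every operator on $\Lambda$ is a PEPO with $D\le q^{2N}$. So in the upper bounds we may assume that $N$ exceeds any given constant.

\subsection{Polynomials}

\begin{proof}[Proof of Theorem \ref{thmpoly}]
Let the polynomial be $\sum_j\pi_jH^j$. Take $b=\Lambda$ and $\zeta=-1$ in Lemma \ref{trotter}, and $f(j)=j!\,\pi_j$. The polynomial is then $\sum_M\alpha_M\sum_nf(|n|)\cN^M_n$.

Let $K$ be the least even integer with $K\ge3d+\log_2m$, and let $r$ be the least power of $K$ with $r^{d+1}>2^dm$. Then $r\le K^K$ and $r\le CKm^{1/(d+1)}$. Since $m\le L^d$, we have $2r\le L$ for large $N$. If $|n|\le m$, then for some offset at most $m/r<r^d$ occupied legs cross the grid. So every such $n$ is admissible. Apply Theorem \ref{thmRG} with $P=\max(Cm,r)$, and take the direct sum over $M$.
\end{proof}

\subsection{Disentangling}

We prove Theorems \ref{thmexp} and \ref{thmgs} together. Since $k\ge\log N$, we may assume that $k$ is large. Set
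\begin{equation}\label{params}
\ell=\lceil10k\rceil,\qquad K=2\lceil\log k\rceil,\qquad r=\text{the least power of $K$ with }r^{d+1}\ge C_0k .
\end{equation}
The constant $C_0$ is fixed in Lemma \ref{trunc}. For large $k\le N$ we have $K\ge3d$, $r\le K^K$, $r\le\ell$ and $2r\le L$.

One offset cannot serve the whole lattice, because in a large volume every offset fails somewhere. We therefore first reduce the problem to boxes of side $O(k)$. For $F\subset\cE$ define
\[
U(F)=\exp\Bigl(-\zeta\sum_{e\in F}h_e\Bigr)\qquad\text{or}\qquad U(F)=e^{\Theta(\mathbf 1_F)} .
\]
We refer to these as the exponential case and the ground state case. In the first we assume $|\zeta|\le\zeta_0:=(32d(3^d+1))^{-1}$.

Let $W_i$ be the set of edges crossing the planes $x_i\in\frac12+2\ell\mathbb Z$, and $W'_i$ the set crossing the planes $x_i\in\frac12+\ell+2\ell\mathbb Z$. The operator $U(F\setminus W_i)^{-1}U(F)$ is a disentangler which accounts for the coupling across $W_i$. It acts mostly near $W_i$, so it changes little if we also cut $W'_i$. Following \cite{HHKL}, we thus make the substitution
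\begin{equation}\label{subst}
U(F)^{\pm1}\ \longrightarrow\ U(F\setminus W_i)^{\pm1}\;U\bigl(F\setminus(W_i\cup W_i')\bigr)^{\mp1}\;U(F\setminus W_i')^{\pm1}.
\end{equation}
Start from $U(\cE)$ and apply \eqref{subst} to every factor, for $i=1,\dots,d$ in turn. The result $V$ is a product of $3^d$ layers. Each layer is a tensor product of operators $G_b$ over boxes $b$ of side at most $2\ell$, separated by planes at least $\ell$ apart. Boxes in different layers are regarded as different.

Each $G_b$ is the value at $z\equiv1$ of a function $G_b(z)$ from Lemma \ref{trotter} or Lemma \ref{replica}. We give each box its own couplings $z_{b,e}$, and denote the resulting product by $V(z)$.

\begin{lemma}\label{disent}
In both cases $\|U(\cE)^{-1}V-1\|\le Ce^{-2k}$. Moreover, if all $|z_{b,e}|\le8$, then
\begin{equation}\label{stable}
\|V^{-1}V(z)\|\le\exp\bigl(C\,\#\{(b,e):z_{b,e}\ne1\}\bigr).
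\end{equation}
\end{lemma}

\begin{proof}
A connected set of fewer than $\ell$ edges misses $W_i$ or $W_i'$, for each $i$. If all couplings outside such a set vanish, then each substitution \eqref{subst} is an identity. We use this observation in both cases.

\emph{Exponential case.} Let $Y$ be a product of factors $\exp(-\zeta_j\sum_{e\in F_j}h_e)$ with $t:=\sum|\zeta_j|\le1/(16d)$. Expand $Y^{-1}h_eY$ in nested commutators. Before the $i$-th commutator is taken, a term involves at most $i+1$ sites, and these meet at most $2d(i+1)$ edges. Hence
\begin{equation}\label{conj}
\|Y^{-1}h_eY\|\le\sum_{j\ge0}\frac{t^j}{j!}\prod_{i=1}^j4d(i+1)=\sum_{j\ge0}(j+1)(4dt)^j\le2 .
\end{equation}

Put $\Omega(\zeta)=U(\cE)^{-1}V$. Then $\Omega^{-1}\partial_\zeta\Omega$ is a sum of $O(N)$ terms $\pm Y^{-1}h_eY$. By \eqref{conj} its norm is at most $CN$ for $|\zeta|\le2\zeta_0$. Multiply each $h_e$ by a variable $y_e$, the same in all layers. The monomial $y^n$ appears at order $\zeta^{|n|-1}$. It appears only if its support is connected, since it comes from nested commutators. If also $|n|<\ell$, its coefficient vanishes by the observation above. So $\Omega^{-1}\partial_\zeta\Omega=O(\zeta^{\ell-1})$. By Schwarz's lemma its norm is at most $CN2^{-\ell}\le Ce^{-2k}$ for $|\zeta|\le\zeta_0$. Integrating in $\zeta$ gives the first claim.

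For the second, view $V$ as an evolution with a piecewise constant generator, and pass to the interaction picture. The perturbation is conjugated by operators $Y$ as above. So \eqref{conj} gives $\|V^{-1}V(z)\|\le\exp(2|\zeta|\sum|z_{b,e}-1|)$.

\emph{Ground state case.} All operators lie in $\cA$ and commute. Let $\Theta^{(j)}$ be the part of $\Theta$ of total degree $j$. By Cauchy's estimate, $|\Theta^{(j)}(z)|\le2^{-j}$ for $|z_e|\le8$. We have $U(\cE)^{-1}V=e^\Xi$, where $\Xi$ is a signed sum of $3^d+1$ operators $\Theta(\mathbf 1_F)$. By Lemma \ref{KT} and the observation above, the terms of degree less than $\ell$ cancel. So $\|\Xi\|\le CN2^{-\ell}$, which gives the first claim.

The terms of $\Theta_b^{(j)}$ which involve $z_e$ act within distance $j$ of $e$. Therefore
\[
\|\Theta_b(z)-\Theta_b(1)\|\le\#\{e:z_e\ne1\}\sum_j2(2j+2)^d2^{-j},
\]
and \eqref{stable} follows.
\end{proof}

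\subsection{Truncation}

Let $\overline G_b=\sum_{n\ \rm admissible}(G_b)_n$, and let $\overline V$ be $V$ with every $G_b$ replaced by $\overline G_b$. We cannot bound the error by summing the norms of the omitted terms, since that would lose a factor exponential in the volume of a box. We use inclusion-exclusion and analyticity instead.

\begin{lemma}\label{trunc}
If $C_0$ is large enough, then $\|V^{-1}\overline V-1\|\le Ce^{-2k}$. The same bound holds for each $\|G_b^{-1}\overline G_b-1\|$.
\end{lemma}

\begin{proof}
Definition \ref{adm} involves constraints $\gamma$ of the form $n(F_\gamma)<m_\gamma$, each attached to a box $b$. They are of two types:
\begin{align*}
\text{type 1:}\quad&F_\gamma=\partial B,&&|F_\gamma|\le2dr^{d-1},&&m_\gamma=r^d;\\
\text{type 2:}\quad&F_\gamma=\cE(B),&&|F_\gamma|\le dr^d,&&m_\gamma=2^{-d}r^{d+1}.
\end{align*}
An edge of $b$ lies in at most two sets of type 1 and one of type 2. Let $I_\gamma$ be the indicator that $\gamma$ is violated. The indicator that all boxes are admissible is
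\begin{equation}\label{incl}
\prod_b\Biggl\{\prod_{\gamma\text{ of type 2}}(1-I_\gamma)\Biggr\}\Biggl\{1-\prod_{a=0}^{r-1}\Bigl(1-\prod_{\substack{\gamma\text{ of type 1}\\ \text{with offset }a}}(1-I_\gamma)\Bigr)\Biggr\}.
\end{equation}
This is a multilinear polynomial in the $I_\gamma$, with constant term $1$.

For a set $\Gamma$ of constraints, let $V_\Gamma$ be the sum of those Taylor coefficients of $V(z)$ whose index violates all of them. Introduce a variable $w_\gamma$ for each $\gamma\in\Gamma$. Let $z_{b,e}$ be the product of the $w_\gamma$ over those $\gamma\in\Gamma$ which are attached to $b$ and have $e\in F_\gamma$. Then $V_\Gamma$ is the sum of the coefficients of $\prod w_\gamma^{j_\gamma}$ with all $j_\gamma\ge m_\gamma$. On the torus $|w_\gamma|=2$ we have $|z_{b,e}|\le8$. So \eqref{stable} and Cauchy's estimate give
\[
\|V^{-1}V_\Gamma\|\le\prod_{\gamma\in\Gamma}2^{1-m_\gamma}e^{C|F_\gamma|}.
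\]
For large $r$, a factor of type 1 is at most $\delta_1=e^{-r^d/2}$, and a factor of type 2 is at most $\delta_2=e^{-cr^{d+1}}$.

There are at most $3^dN$ boxes. Each has at most $\nu=(2\ell)^d$ cells for a given offset. Expanding \eqref{incl} in monomials, we obtain
\[
\|V^{-1}\overline V-1\|\le\Bigl\{(1+\delta_2)^\nu\Bigl(1+\bigl((1+\delta_1)^\nu-1\bigr)^r\Bigr)\Bigr\}^{3^dN}-1 .
\]
By \eqref{params}, $\nu$ is bounded by a fixed power of $r$. So for large $k$ we have $(1+\delta_1)^\nu-1\le e^{-r^d/4}$, and the expression in braces is at most $1+e^{-c'r^{d+1}}$. Here $c'>0$ does not depend on $C_0\ge1$. Take $C_0\ge3/c'$ and use $N\le e^k$.

The proof of \eqref{stable} also applies to a single factor $G_b$. The argument above then gives the last claim.
\end{proof}

\begin{remark}
A fixed grid would only give the accuracy $\delta_1$. The extra power of $r$ in the exponent appears because all $r$ offsets have to fail.
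\end{remark}

\subsection{The upper bounds}

Every admissible $n$ has $|n|\le m:=(2\ell)^dr^{d+1}$, and $m\le k^C$. We use Lemmas \ref{trotter} and \ref{replica} with this $m$, and Theorem \ref{thmRG} with $f=\mathbf 1_{[0,m]}$ and $P=k^C$.

\begin{proof}[Proof of Theorem \ref{thmexp}]
By Lemma \ref{trotter}, Theorem \ref{thmRG} and a direct sum, each $\overline G_b$ is a PEPO with
\begin{equation}\label{cost}
\log D\le CK^{d+7}r\log k\le Ck^{1/(d+1)}(\log k)^{d+9}.
\end{equation}
It lives within distance $2r\le2\ell$ of $b$. So each edge is used by $O(1)$ boxes, and $\overline V$ obeys \eqref{cost} as well. By Lemmas \ref{disent} and \ref{trunc},
\[
\overline V=e^{-\zeta H}(1+\Xi),\qquad\|\Xi\|\le Ce^{-2k}.
\]

We pass to general $\tau$ as in \cite{MSVC}. Let $M=1+\lfloor|\tau|/\zeta_0\rfloor$, $\zeta=\tau/M$ and $X=\overline V^{\,M}$. Since $H$ is Hermitian, $\|e^{-\zeta H}\|_{Mp}^M=\|e^{-\tau H}\|_p$. Expanding $X$ in $\Xi$ and using H\"older's inequality, we get
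\[
\|X-e^{-\tau H}\|_p\le\bigl((1+\|\Xi\|)^M-1\bigr)\|e^{-\tau H}\|_p .
\]
The prefactor is at most $C(1+|\tau|)e^{-2k}\le\eps$. The bound \eqref{cost} is multiplied by $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmgs}]
Let $\overline G'_b$ be the sum of the operators $G'_n$ of Lemma \ref{replica} over admissible $n$, and let $X$ be the product of all $\overline G'_b$. As above, $X$ is a PEPO obeying \eqref{cost}.

We have $\|\overline G'_b-\overline G_b\|\le e^{-m^2}$. Also $\|\overline G_b^{-1}\|\le2e^{|b|}\le2e^m$, by Lemmas \ref{KT} and \ref{trunc}. All these operators commute, so $X=\overline V(1+O(Ne^{m-m^2}))$. With Lemmas \ref{disent} and \ref{trunc} this gives
\[
X\ket0=\bigl(1+O(e^{-2k})\bigr)\,e^{\Theta(1)}\ket0,
\]
where the error is an operator of the stated norm. The left side is a PEPS. Divide it by the norm of $e^{\Theta(1)}\ket0$.
\end{proof}

\subsection{The lower bound}

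\begin{proof}[Proof of Theorem \ref{thmlower}]
In this proof constants may depend on $\beta$ and $\lambda$. Let $2\le s\le L/2$. Place in $\Lambda$ at least $\nu\ge cN/s^d$ disjoint boxes, each the union of two cubes $A$, $B$ of side $s$ which are adjacent in the first direction. We think of a spin as a site which is empty or filled. Let
\[
h_e=-\ket{01}\bra{10}-\ket{10}\bra{01}
\]
on the edges in the first direction inside these boxes, and $h_e=0$ elsewhere. Each box then consists of $s^{d-1}$ independent hopping chains of length $2s$. For (b), let $h_v$ give energy $1$ to an empty site in a cube $A$, and to a filled site anywhere else.

\emph{One chain.} Denote its two halves also by $A$ and $B$. For an $s\times s$ matrix $Q$, let $\wedge Q$ be the $2^s\times2^s$ matrix of all its minors, with zeros between subsets of different sizes. Its singular values are the products of subsets of the singular values of $Q$. So the largest and the smallest have product $|\det Q|$. Consequently, if $\|g\wedge Q\|\le1$ for a number $g$, then
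\begin{equation}\label{sv}
\text{all $2^s$ singular values of $g\wedge Q$ are at least }|g|\cdot|g\det Q| .
\end{equation}

For (a), view $e^{-\beta H}/\|e^{-\beta H}\|_p$ as a matrix between the indices on $A$ and those on $B$. Its Hilbert--Schmidt norm is at most $1$. Consider the submatrix in which all particles start in $A$ and end in $B$. The chain is a free fermion system. So this submatrix is $g\wedge Q$, where $Q$ is a block of the one-particle propagator and $g\ge e^{-Cs}$. The matrix $-H$ has nonnegative entries, and $s^2$ hops take the filled half $A$ to the filled half $B$. Hence $\det Q\ge\beta^{s^2}/(s^2)!$.

For (b), the ground state $\psi$ overlaps the configuration with $A$ filled and $B$ empty, by Lemma \ref{KT}. Being nondegenerate, it is a Slater determinant of $s$ particles. Index its amplitudes by the holes in $A$ and the particles in $B$. Up to signs of rows, they form a matrix $g\wedge Q$, and $|g|$ and $|g\det Q|$ are the moduli of two amplitudes. By the Perron--Frobenius theorem we may take all $s$-particle amplitudes positive. The eigenvalue equation then gives $\psi(x)\ge\lambda\psi(y)/(4s)$ for configurations $x,y$ which differ by one hop. The largest amplitude is at least $2^{-s}$, and any two configurations are at most $s^2$ hops apart. So all amplitudes are at least $2^{-s}(\lambda/4s)^{s^2}$.

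In both cases \eqref{sv} shows that the chain has at least $2^s$ Schmidt coefficients which are at least $e^{-Cs^2\log s}$.

\emph{The lattice.} Taking the tensor product of the chains, we see that each box has at least $2^{s^d}$ Schmidt coefficients between $A$ and $B$ which are at least
\[
\delta=e^{-Cs^{d+1}\log s}.
\]
Choose $s=\lfloor c(k/\log k)^{1/(d+1)}\rfloor$, with $c$ so small that $\delta^2\ge e^{-k/2}$. For large $k\le N$ we have $2\le s\le L/2$.

Suppose that $D<2^{s/(2d)}$. At most $2ds^{d-1}$ edges leave a cube $A$. So the approximating network has Schmidt rank less than $2^{s^d}$ between $A$ and its complement.

Consider first (b), and (a) with $p=2$, where we treat operators as vectors. For each cube $A$, the network is fixed by an orthogonal projector of rank less than $2^{s^d}$ acting on $A$. The normalized target is a tensor product over the boxes and the remaining sites. So the product of these projectors reduces its squared norm to at most $(1-\delta^2)^\nu$. Hence
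\[
\eps^2\ge1-(1-\delta^2)^\nu\ge\tfrac12\min(1,\nu\delta^2).
\]
Since $\eps\le1/2$, we get $\delta^2\le2\eps^2/\nu\le Cs^de^{-k}$.

For $p=1$, trace out everything except one box. This increases neither the Schmidt rank nor the trace distance, and the trace norm dominates the Hilbert--Schmidt norm. So $\delta\le\eps$. For $\eps\le1/N$ this gives $\delta^2\le e^{-k}$.

Both conclusions contradict $\delta^2\ge e^{-k/2}$ for large $k$. Therefore $D\ge2^{s/(2d)}$, which is \eqref{lower}.
\end{proof}

\subsection{Comparison with the one-dimensional arguments}

For $d=1$, Theorem \ref{thmpoly} is essentially the bound of \cite{AKLV} on the entanglement rank of $H^m$. Theorem \ref{thmexp} is then contained in \cite{KAA}, where the dependence on $\beta$ is better than ours. Two things are simpler on a chain.

First, a bound on the Schmidt rank at every cut already gives a matrix product representation. For $d\ge2$ rank bounds do not give a PEPO, as the parameter count in Sec.~\ref{strategy} shows. The RG equation \eqref{RGmap} takes the place of that step.

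Second, a block of length $k$ has energy $O(k)$, so its exponential is close to a polynomial of degree $O(k)$. A box of side $k$ in $d$ dimensions needs degree $k^d$, and Theorem \ref{thmpoly} alone would give the exponent $d/(d+1)$. This is why Definition \ref{adm} restricts the number of occupied legs in each cell, and not in the whole box.

\section{Final remarks and open problems}\label{final}

We have shown that the bond dimension of thermal states and of weakly coupled ground states obeys the law \eqref{law}. The upper bounds hold for every Hamiltonian in the stated classes. The lower bounds are worst-case statements, and our examples depend on $N$ and $\eps$. The constants are large, and we make no claim about the cost of contracting the networks.

Several questions remain.
\begin{itemize}
\item Theorem \ref{thmgs} requires weak coupling. We do not know whether a spectral gap alone implies \eqref{law}. For $d=1$ this would improve the exponent $3/4$ of \cite{AKLV} to $1/2$.
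\item The natural next cases are ordered and topological phases, and in particular quantum systems near a discontinuity fixed point as in \cite{KR2}. Theorem \ref{thmRG} applies to any network. What is missing are substitutes for Lemmas \ref{replica} and \ref{disent}.
\item Our bound on $\log D$ is linear in $|\tau|$. The optimal joint dependence on $\beta$ and $\eps$ is open, as is the correct power of $\log k$.
\item For a translation invariant Hamiltonian, our tensors still vary from site to site. It would be interesting to know whether variational optimization over a single tensor finds the convergence rate $\exp(-(\log D)^{d+1+o(1)})$.
\end{itemize}

\appendix

\section{Kirkwood--Thomas expansion}\label{appKT}

We prove Lemma \ref{KT}, following the method of \cite{DK,Yarotsky,BDL}. Let $\ket X=\sigma_X\ket0$ and $H_0\ket X=E_X\ket X$, so that $E_X\ge|X|$. Since $[H_0,\sigma_X]=E_X\sigma_X$, the vector $e^\Theta\ket0$ is an eigenvector if and only if
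\begin{equation}\label{KTeq}
\theta_X=-\frac\lambda{E_X}\sum_ez_e\bra Xe^{-\Theta^e}h_e\,e^{\Theta^e}\ket0\qquad\text{for all }X\ne\emptyset .
\end{equation}
Here $\Theta^e$ consists of the terms of $\Theta$ which meet $e$. Let $\Phi(\Theta)$ be the element of $\cA$ whose coefficients are the right sides of \eqref{KTeq}.

Suppose $|\Theta|\le1$ and $|z_e|<16$. The coefficients of $\Theta^e$ have total modulus at most $2$. Expand the two exponentials. A term containing $\sigma_{X_1},\dots,\sigma_{X_j}$ contributes to at most $q^2$ labelled sets $X$, each of which agrees with $\bigcup X_i$ outside $e$.

Fix a site $v$ and sum over $X\ni v$. The at most $2d$ edges containing $v$ contribute at most $C|\lambda|$. For any other edge, $v\in X_i$ for some $i$. Then $E_X\ge\max(1,|X_i|-2)\ge|X_i|/3$, which compensates for the at most $2d|X_i|$ edges meeting $X_i$. We conclude that $|\Phi(\Theta)|\le C|\lambda|$ on the unit ball.

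By Cauchy's estimate, $\Phi$ is a contraction of the ball $|\Theta|\le1/2$ if $\lambda_0$ is small. Its iterates, started at $0$, converge uniformly in $z$ to an analytic fixed point. The connectedness and support properties of the Taylor coefficients are preserved by $\Phi$, so they hold in the limit.

Finally, take $z_e\equiv t\in[0,1]$. The eigenvalue of $e^\Theta\ket0$ is continuous in $t$, and it is the lowest one at $t=0$. The lowest eigenvalue stays isolated and simple \cite{Yarotsky}. So $e^{\Theta(1)}\ket0$ is the ground state. \qed

\end{document}
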